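\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newcommand{\newsection}[1]{\subsection{#1}\mbox{}\par}
\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[Subconvex bounds for twisted adjoint $L$-functions]
{Subconvex bounds for twisted adjoint $L$-functions\\ on $\GL(3)$ and $\GL(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Subconvexity, Adjoint $L$-functions, Character sums}
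\subjclass[2020]{Primary 11F66; Secondary 11F70, 11L40, 11M41}

\begin{abstract}
Let $\pi$ be a fixed cuspidal automorphic representation of $\GL(n)$ over $\Q$, with $n=3$ or $4$. We break the convexity bound for the twisted adjoint $L$-functions $L(\frac12+it,\pi,\Ad\otimes\chi)$ in terms of the conductor $q$ of $\chi$. These have degree $8$ and $15$ and are not known to be automorphic in general. We require $q$ to be squarefree, with prime factors at most $q^\theta$ for some $\theta<\frac15$, and the conductor of $\chi^n$ to be at least a small power of $q$. The same bound holds for larger $n$ whenever the $L$-function is entire. The main step is an estimate for Rankin--Selberg $L$-functions near the edge of the critical strip, which we obtain by applying the $q$-analogue of van der Corput's method to sums of operators. We do not assume the Ramanujan conjecture. The case of prime moduli is left open.
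\end{abstract}

\maketitle

\newsection{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_\Q)$, $n\ge2$, and let $S$ be the set of primes at which it ramifies. Let $\chi$ be a primitive Dirichlet character whose modulus $q>1$ has no prime factor in $S$. We consider the Rankin--Selberg $L$-function and the twisted adjoint $L$-function
\begin{equation}\label{1.1}
R(s)=L\bigl(s,(\pi\otimes\chi)\times\tilde\pi\bigr),\qquad
L(s,\pi,\Ad\otimes\chi)=\frac{R(s)}{L(s,\chi)},
\end{equation}
both without their gamma factors. As usual, $s=\sigma+it$. The function $R$ is entire. The quotient is conjectured to be entire, and for $n\le4$ this is a theorem of Yang~\cite{Y}. When it is entire, it obeys the convexity bound
\begin{equation}\label{1.2}
L(\tfrac12+it,\pi,\Ad\otimes\chi)\ll_{\pi,t,\epsilon}q^{\frac{n^2-1}4+\epsilon}.
\end{equation}

Our main result lowers the exponent in \eqref{1.2} under the following conditions, in which $0<\theta,\eta\le1$ are fixed:
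\begin{equation}\label{1.3}
\begin{gathered}
q\text{ is squarefree, its prime factors are at most }q^\theta,\\
\text{and the conductor of }\chi^n\text{ is at least }q^\eta.
\end{gathered}
\end{equation}
The moduli allowed here have positive density in the integers.

\begin{theorem}\label{main}
Let $n=3$ or $4$, let $\theta<\frac{n-1}{4n-2}$ and let $\eta>0$. Then there is a $\delta=\delta(n,\theta,\eta)>0$ such that, for every $\chi$ as in \eqref{1.3} and every $t\in\R$,
\begin{equation}\label{1.4}
L(\tfrac12+it,\pi,\Ad\otimes\chi)\ll_{\pi,t,\theta,\eta}q^{\frac{n^2-1}4-\delta}.
\end{equation}
For $n\ge5$ the same bound holds for each such $\chi$ for which $L(s,\pi,\Ad\otimes\chi)$ is entire.
\end{theorem}

When $n=2$, the adjoint $L$-function is a standard $L$-function on $\GL(3)$ by Gelbart and Jacquet~\cite{GJ}. Subconvex bounds for its twists go back to Blomer~\cite{Bl}, for quadratic characters, and to Munshi~\cite{M2,M4}, for factorable and for prime moduli. In higher rank, Nelson~\cite{N} proved subconvexity for standard $L$-functions in the spectral and $t$-aspects, and Hu and Nelson~\cite{HN} treated $U(n+1)\times U(n)$ in certain conductor aspects. Soundararajan~\cite{So} and Soundararajan and Thorner~\cite{ST} obtained logarithmic savings for wide classes of $L$-functions. For $n\ge3$ the adjoint lift of a general $\pi$ is not known to be automorphic, and we are not aware of an earlier power saving in \eqref{1.2} in this generality.

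If the order of $\chi$ is prime to $n$, then $\chi^n$ has conductor $q$. This gives the following special case, which for $n=3$ includes quadratic twists.

\begin{corr}
Let $n=3$ or $4$. There is an absolute constant $\delta>0$ such that \eqref{1.4} holds whenever $\chi$ has order prime to $n$ and $q$ is squarefree with all prime factors at most $q^{1/6}$.
\end{corr}

One cannot prove Theorem~\ref{main} just by dividing a subconvex bound for $R(\frac12+it)$ by $L(\frac12+it,\chi)$. The denominator may vanish, and even where it has size one we would need to save more than $q^{1/4}$ in the numerator. We shall work near the line $\sigma=1$ instead, where the convexity bound for $R$ is $q^{\frac{n^2}2(1-\sigma)+\epsilon}$. The next result replaces $\frac{n^2}2$ by nearly $\frac{n(n-1)}2$ when $\theta$ is small. It is unconditional in every rank.

\begin{theorem}\label{RS}
Let $n\ge2$ and $\beta>\frac{n(n-1)}2+(2n-1)\theta$. Then there is a $\kappa=\kappa(n,\theta,\eta,\beta)\in(0,\frac12)$ such that, for every $\chi$ as in \eqref{1.3} and every $T>0$,
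\begin{equation}\label{1.5}
R(1-\kappa+it)\ll_{\pi,T,\theta,\eta,\beta}q^{\beta\kappa},\qquad|t|\le T.
\end{equation}
\end{theorem}

The restriction on $\theta$ in Theorem~\ref{main} says exactly that we may take $\beta<\frac{n^2-1}2$ here. In \S2 we show that this is enough. Relating subconvexity to behavior near $\sigma=1$ through Jensen's formula is an idea that appears in Heath-Brown~\cite{HB2} and in \cite{ST}.

In \S3 we express $R$ by a Rankin--Selberg integral with ramified test vectors, as in the period methods of Bernstein and Reznikov~\cite{BR} and Michel and Venkatesh~\cite{MV}. Averaging over a compact group turns the integrand into a lattice sum of operators, each of which is a tensor product over the primes dividing $q$. In \S4 we estimate this sum by the $q$-analogue of van der Corput's method, due to Heath-Brown~\cite{HB1} and Graham and Ringrose~\cite{GR}. The point is that their method still works for operators, with no loss in the dimension.

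From now on, implied constants may depend on $\pi$, $\theta$, $\eta$, $\beta$, $\epsilon$ and on a bound for $|t|$, but never on $\chi$. We may assume that $q$ is large.

\newsection{Proof of the subconvex bound}

We first assume Theorem~\ref{RS} and deduce Theorem~\ref{main}. Write $F(s)=L(s,\pi,\Ad\otimes\chi)$ and $d=n^2-1$.

Yang's theorem~\cite{Y} says that, for $n\le4$, the quotient of completed $L$-functions $\Lambda(s,(\pi\otimes\chi)\times\tilde\pi)/\Lambda(s,\chi)$ is entire unless $\chi\ne1$ and $\pi\otimes\chi\cong\pi$. This exception does not occur for us, since $\chi$ ramifies at a prime where $\pi$ does not. The archimedean factor of the quotient is a product of gamma functions, so $F$ is entire. For $n\ge5$ this is our hypothesis.

In either case $F$ has finite order, being an entire quotient of entire functions of finite order. On $\sigma=1+\epsilon$ the Euler products of $R$ and $L(s,\chi)$ converge absolutely~\cite{JS}, and so $F\ll1$ there. On $\sigma=-\epsilon$ their functional equations give $F\ll(q(1+|t|))^{d(\frac12+\epsilon)}$. By the Phragm\'en--Lindel\"of principle,
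\begin{equation}\label{2.1}
F(s)\ll\bigl(q(1+|t|)\bigr)^{\frac d2(1-\sigma)+\epsilon},\qquad0\le\sigma\le1,
\end{equation}
uniformly in $t\in\R$.

Choose $\beta<d/2$ as in Theorem~\ref{RS}, and set
$$\sigma_0=1-\kappa,\qquad c=\min\bigl(1,\tfrac\kappa4(\tfrac d2-\beta)\bigr).$$
Fix $t\in\R$. We claim that the set
$$E=\bigl\{y\in\R:\ |L(\sigma_0+iy,\chi)|\ge q^{-c}\bigr\}$$
satisfies
\begin{equation}\label{2.2}
|E_0|\ge c/2,\qquad\text{where }E_0=E\cap[t-4/c,\,t+4/c].
\end{equation}

To prove this, note that by partial summation $h(s)=L(s,\chi)/(2qs)$ is bounded by $1$ for $\sigma\ge\frac12$. Hence
$$\log|h(\sigma_0+1+it)|\le\int_\R\log|h(\sigma_0+iy)|\,d\nu(y),\qquad
d\nu(y)=\frac{dy}{\pi(1+(y-t)^2)}.$$
The left side is $-\log q+O(1)$. The integrand is nonpositive, and off $E$ it is at most $-(1+c)\log q$. Thus $(1+c)\,\nu(\R\setminus E)\le1+o(1)$, so that $\nu(E)\ge c/3$ for large $q$. The set $|y-t|>4/c$ has $\nu$-measure less than $c/6$, and the density of $\nu$ is less than $\frac13$. This gives \eqref{2.2}.

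Now consider
$$F_1(s)=F(s)\,q^{-\frac d2(1-s)}(s+1)^{-n^2}$$
in the strip $0\le\sigma\le\sigma_0$. By \eqref{2.1} it is $O(q^\epsilon)$ throughout the strip. By \eqref{1.5} and the definition of $E$,
$$F_1(\sigma_0+iy)\ll q^{\beta\kappa+c-\frac d2\kappa}\le q^{-3c},\qquad y\in E_0.$$
The Poisson kernel of the strip is positive and continuous. So \eqref{2.2} shows that the harmonic measure of $\sigma_0+iE_0$ at the point $\frac12+it$ is at least some $\omega_0>0$ which depends only on $c$ and $\kappa$. The two-constants theorem now gives $F_1(\frac12+it)\ll q^{\epsilon-3c\omega_0}$. This yields \eqref{1.4} with $\delta=c\omega_0$.

\newsection{Proof of the Rankin--Selberg bound}

Let $G=\GL_n$, and let $N$ be its upper triangular unipotent subgroup. Vectors are rows, and $P$ is the stabilizer of $e_n=(0,\dots,0,1)$. We embed $G'=\GL_{n-1}$ in $P$ as the upper left block and put $N'=N\cap G'$. Let $K_p=G(\Z_p)$, and let $K_p(r)$ be its principal congruence subgroup of level $r$. All $p$-adic Haar measures give volume one to the integral points. Whittaker models are taken with respect to $u\mapsto\psi(\sum u_{i,i+1})$, where $\psi$ is the standard character of $\A/\Q$. We also regard $\chi$ as an id\`ele class character $\prod\chi_p$.

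We shall use the following facts from Rankin--Selberg theory \cite{JS,JPSS,J}. Let $\phi\in\pi$ be a smooth cusp form with Whittaker function $\prod W_p$, and let $\Phi=\prod\Phi_p$ be a Schwartz--Bruhat function on $\A^n$. Then, with a fixed normalization of measures, for $\sigma>1$ we have
\begin{equation}\label{3.1}
I(s):=\int_{G(\Q)\backslash G(\A)}|\phi(g)|^2\chi(\det g)\sum_{0\ne v\in\Q^n}\Phi(vg)\,|\det g|^s\,dg=\prod_{p\le\infty}Z_p(s),
\end{equation}
where
$$Z_p(s)=\int_{N\backslash G(\Q_p)}|W_p(g)|^2\chi_p(\det g)\Phi_p(e_ng)\,|\det g|^s\,dg.$$
Everything here converges absolutely, and the formula also holds for the trivial character. The local integrals continue meromorphically, and for suitable data they do not vanish identically. For normalized unramified data, $Z_p$ is the Euler factor of $R$. Finally, for $p<\infty$, Bernstein~\cite{Be} showed that
$$\|W\|^2=\int_{N'\backslash G'(\Q_p)}|W(h)|^2\,dh$$
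is a $G(\Q_p)$-invariant norm on the Whittaker model of $\pi_p$.

By the Iwasawa decomposition, for $p<\infty$,
\begin{equation}\label{3.2}
\int_{N\backslash G}f(g)\,dg=\int_{K_p}\int_{\Q_p^\times}\int_{N'\backslash G'}f(zhk)\,|\det h|^{-1}\,dh\,d^\times z\,dk.
\end{equation}
Suppose that $r>1$ is a power of $p$, that $K_p(r)$ fixes $W_p$, and that $\chi_p$ is trivial on $1+r\Z_p$. Let $\Phi_p$ be the indicator function of $e_n+r\Z_p^n$. When we apply \eqref{3.2} to $Z_p$, only units $z$ contribute, and these can be absorbed into $k$. Then $k$ runs over $P(\Z_p)K_p(r)$, and the inner integral does not depend on $k$. Therefore
\begin{equation}\label{3.3}
Z_p(s)=\operatorname{vol}\bigl(P(\Z_p)K_p(r)\bigr)\int_{N'\backslash G'}|W_p(h)|^2\chi_p(\det h)\,|\det h|^{s-1}\,dh.
\end{equation}

We begin by choosing the data at the primes $p\mid q$. Let $V_p$ be the Hilbert space of $K_p(p)$-fixed vectors in the Whittaker model of $\pi_p$, and put
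$$D_p=\prod_{i=1}^{n-1}(p^i-1),\qquad\Phi_p=(p^n-1)\,\mathbf 1_{e_n+p\Z_p^n}.$$
Since $\pi_p$ embeds in an unramified principal series, $\dim V_p$ is at most the number of complete flags in $\F_p^n$. Thus
\begin{equation}\label{3.4}
\dim V_p\le2^nD_p.
\end{equation}
The vector in the next lemma is a variant of the standard Howe vectors (see \cite{Ba}).

\begin{lemma}\label{local}
For $p\mid q$ there is a unit vector $W_p\in V_p$ with the following properties. First,
\begin{equation}\label{3.5}
|Z_p(s)|=p^{-\frac{n(n-1)}2(1-\sigma)}.
\end{equation}
Second, let $\Pi_k$ be the orthogonal projection of $V_p$ onto the line spanned by $\pi_p(k)W_p$, and define
$$U_p(v)=D_p\int_{K_p}\Phi_p(vk)\chi_p(\det k)\,\Pi_k\,dk,\qquad v\in\Z_p^n.$$
Then $U_p(v)$ depends only on $v$ modulo $p$, vanishes if $v\equiv0$, and satisfies
\begin{equation}\label{3.6}
\|U_p(v)\|\le1,\qquad U_p(\lambda v)=\chi_p(\lambda)^{-n}U_p(v),\quad\lambda\in\Z_p^\times.
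\end{equation}
\end{lemma}

\begin{proof}
Let $a=\operatorname{diag}(p^{1-n},\dots,p^{-1},1)$ and $J=N(\Z_p)K_p(p)$. The formula $\vartheta(u)=\psi_p(p^{-1}\sum u_{i,i+1})$ defines a character of $J/K_p(p)=N(\F_p)$. If $W^0$ is the spherical Whittaker function with $W^0(1)=1$, we set
$$W(g)=\int_{N(\Z_p)}\overline{\vartheta(u)}\,W^0(gua^{-1})\,du.$$
Since $W^0(aua^{-1})=\vartheta(u)$, we have $W(a)=1$. Let $B^-$ be the group of lower triangular matrices in $K_p(p)$. Then $J=N(\Z_p)B^-$, and $B^-$ fixes $\pi_p(a^{-1})W^0$ because $aB^-a^{-1}\subset K_p$. Hence $W$ is the projection of $\pi_p(a^{-1})W^0$ onto the $\vartheta$-eigenspace of $J$. In particular, $W\in V_p$.

We claim that, with $K'=K_p(p)\cap G'$,
\begin{equation}\label{3.7}
\text{the restriction of $W$ to $G'$ is supported on }N'aK'.
\end{equation}
Let $g\in P$ satisfy $W(g)\ne0$. We are free to multiply $g$ by $N$ on the left and by $K'$ on the right. Suppose that rows $i+1,\dots,n$ of $g$ agree with those of $a$, as is the case for $i=n-1$. After a left multiplication, $g=\operatorname{diag}(h,a_{i+1},\dots,a_n)$ with $h\in\GL_i(\Q_p)$. Let $h_i$ be the last row of $h$. Let $u\in N(\Z_p)$ have the entries $x_1,\dots,x_i$ above the diagonal in column $i+1$, and no other off-diagonal entries. Computing $W(gu)=W(gug^{-1}\cdot g)$ in two ways gives
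$$\psi_p(x_i/p)=\psi_p(h_i\cdot x/a_{i+1})\qquad\text{for all }x\in\Z_p^i.$$
This means that $h_i\in a_i(e_i+p\Z_p^i)$. A right multiplication by an element of $K'\cap\GL_i$ now makes row $i$ of $g$ equal to that of $a$, without changing the lower rows. Descending induction on $i$ proves \eqref{3.7}.

Put $W_p=W/\|W\|$. The group $P(\Z_p)K_p(p)$ has volume $(p^n-1)^{-1}$, and $\chi_p(\det h)$ and $|\det h|=p^{n(n-1)/2}$ are constant on $N'aK'$. So \eqref{3.5} follows from \eqref{3.3} and \eqref{3.7}.

It is clear that $U_p(v)$ is periodic and vanishes for $v\equiv0$. The homogeneity in \eqref{3.6} follows from the substitution $k\mapsto\lambda^{-1}k$. To bound the norm, choose $k_0\in K_p$ with $vk_0=e_n$. The integral defining $U_p(v)$ then runs over $k_0P(\Z_p)K_p(p)$, and its integrand is right $J$-invariant. The cosets of $J$ in $P(\Z_p)K_p(p)$ are represented by lifts $b\in G'(\Z_p)$ of the $D_p$ elements of $G'(\F_p)/N'(\F_p)$. Therefore
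$$U_p(v)=\sum_b\chi_p(\det k_0b)\,\Pi_{k_0b}.$$
By \eqref{3.7}, the restrictions of the vectors $\pi_p(b)W_p$ to $G'$ are supported on the disjoint sets $N'aK'b^{-1}$. So these vectors are orthogonal, and hence so are the projections $\Pi_{k_0b}$. This gives $\|U_p(v)\|\le1$.
\end{proof}

The data at the other places will not depend on $q$. For $p\in S$, the theory of the Kirillov model provides a $W_p\ne0$ whose restriction to $G'$ is supported on $N'G'(\Z_p)$. We take $\Phi_p$ as in \eqref{3.3}, with $r=r_p$ large. Since $\chi_p$ is unramified, $Z_p$ is a positive constant independent of $\chi$. Put $M=\prod_{p\in S}r_p$.

At infinity there are two possibilities for $\chi_\infty$, and for each we fix data with $Z_\infty\not\equiv0$. (The usual nonvanishing statement involves two Whittaker functions, but polarization allows us to take them equal.) By dominated convergence and a dilation, we may assume that $\Phi_\infty$ is smooth and supported in the unit ball. At all remaining primes we use normalized unramified data.

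Let $V=\bigotimes_{p\mid q}V_p$, $D=\prod_{p\mid q}D_p$ and $K_S=\prod_{p\in S}K_p$. For $A\in V$, let $\phi_A$ be the cusp form whose Whittaker function is $A$ at the primes dividing $q$ and is as just chosen elsewhere. In \eqref{3.1} we take $\phi=\phi_A$ with $A=\bigotimes_{p\mid q}W_p$. For $x\in\SL_n(\R)$ and $k\in K_S$, define $f(x,k)\in V$ by
$$\phi_A(xk)=\langle A,f(x,k)\rangle,\qquad A\in V.$$
If $k'=(k'_p)\in\prod_{p\mid q}K_p$, then $|\phi(xkk')|^2=\langle(\bigotimes\Pi_{k'_p})f,f\rangle$.

Let ${\mathcal F}$ be a fundamental domain for $\SL_n(\Z)$ in $\SL_n(\R)$. A fundamental domain for $G(\Q)$ in $G(\A)$ is
$$\{\rho^{-1}x:\ \rho>0,\ x\in{\mathcal F}\}\times\prod_pK_p.$$
Integrating first over the $K_p$ with $p\mid q$, we find that, up to a constant factor,
\begin{equation}\label{3.8}
I(s)=\frac1D\int_0^\infty\int_{{\mathcal F}\times K_S}\bigl\langle\Sigma(x,k,\rho)f(x,k),f(x,k)\bigr\rangle\,dx\,dk\ \rho^{-ns}\,\frac{d\rho}\rho,
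\end{equation}
where
\begin{equation}\label{3.9}
\Sigma(x,k,\rho)=\sum_{v\in\Z^n}\Phi_\infty(vx/\rho)\,U(v),\qquad
U(v)=\prod_{p\in S}\Phi_p(vk_p)\cdot\bigotimes_{p\mid q}U_p(v).
\end{equation}

Let $\mu(x)$ be the length of a shortest nonzero vector in $\Z^nx$, so that $\mu(x)\ll1$. We control $f$ by the following weighted $L^2$-estimate.

\begin{lemma}\label{mass}
We have
$$\int_{{\mathcal F}\times K_S}\|f(x,k)\|^2\,\mu(x)^{-n}\,dx\,dk\ll q^\epsilon D.$$
\end{lemma}

\begin{proof}
Apply \eqref{3.1} to $\phi_A$, with the trivial character, with $s=1+\epsilon$, and with $\Phi$ equal to a Gaussian times $\prod_p\mathbf 1_{\Z_p^n}$. Sum over an orthonormal basis of $V$ consisting of pure tensors $A=\bigotimes A_p$. The sum of the $|\phi_A|^2$ is invariant under $K_p$ for $p\mid q$, and equals $\|f\|^2$. All terms are nonnegative. Keeping only a shortest vector and integrating in $\rho$, we see that the left side of \eqref{3.1} is
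$$\gg\int\|f\|^2\mu^{-n(1+\epsilon)}\gg\int\|f\|^2\mu^{-n}.$$

On the right side, the places not dividing $q$ contribute $O(1)$. Let $p\mid q$. A $K_p(p)$-fixed Whittaker function vanishes at $\operatorname{diag}(y_1,\dots,y_n)$ unless $|y_i/y_{i+1}|\le p$ for all $i$. As $K_p(p)$ is normal in $K_p$, it follows that $A_p(hk)=0$ for $h\in G'$ and $k\in K_p$ unless $|\det h|\le p^{n(n-1)/2}$. By \eqref{3.2} and Bernstein's theorem, $Z_p(1+\epsilon)\le2p^{n^2\epsilon}$. The lemma now follows from \eqref{3.4}, since $C^{\omega(q)}\ll q^\epsilon$ for every fixed $C$.
\end{proof}

The cancellation that we need is contained in the next estimate.

\begin{proposition}\label{sum}
Let $(2-\frac1n)\theta<\gamma<2$. Then there is a $\delta_0=\delta_0(n,\theta,\eta,\gamma)>0$ such that, uniformly in $x$ and $k$,
\begin{equation}\label{3.10}
\|\Sigma(x,k,\rho)\|\ll_\gamma\mu(x)^{-n}\times
\begin{cases}\rho^n,&0<\rho\le q^\gamma,\\ \rho^{n-\delta_0},&\rho\ge q^\gamma.\end{cases}
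\end{equation}
\end{proposition}

We defer its proof to \S4, and show here that it implies Theorem~\ref{RS}. Choose $\gamma$ so that
$$\beta_1:=\tfrac{n(n-1)}2+n\gamma<\beta,$$
and let $2\kappa=\min\bigl(\delta_0/n,\,1/(n^2+1)\bigr)$.

The part of \eqref{3.8} with $\rho\le1$ is entire in $s$, because $\Sigma$ vanishes unless $\mu(x)\le\rho$ and cusp forms decay rapidly. By \eqref{3.10} and Lemma~\ref{mass}, the part with $\rho\ge1$ is holomorphic for $\sigma>1-2\kappa$. The same two estimates show that, on compact subsets of the strip $1-2\kappa<\sigma<1$,
$$I(s)\ll q^\epsilon\Bigl(\int_0^{q^\gamma}\rho^{n(1-\sigma)}\,\frac{d\rho}\rho+\int_{q^\gamma}^\infty\rho^{n(1-\sigma)-\delta_0}\,\frac{d\rho}\rho\Bigr)\ll q^{n\gamma(1-\sigma)+\epsilon}.$$

The Euler factors of $R$ at $p\mid q$ equal $1$. Those at $p\in S$ are fixed rational functions of $\chi(p)p^{-s}$. By M\"uller and Speh~\cite{MS} they have no poles in $\sigma>1-\frac2{n^2+1}$, so they are bounded in our strip. Hence \eqref{3.1} and \eqref{3.5} give, on the same compact sets,
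\begin{equation}\label{3.11}
Z_\infty(s)R(s)\ll q^{\beta_1(1-\sigma)+\epsilon}.
\end{equation}

Around any point of the line $\sigma=1-\kappa$ we can draw a circle, contained in the strip, which avoids the zeros and poles of both possible functions $Z_\infty$. We take it so small that $\beta_1(1-\sigma)<\beta\kappa$ on it. Then \eqref{3.11} gives $R\ll q^{\beta\kappa}$ on the circle, and hence inside it, since $R$ is entire. Finitely many such discs cover the segment $|t|\le T$, and \eqref{1.5} follows.

\newsection{Estimates for operator-valued character sums}

It remains to prove Proposition~\ref{sum}. We write $\E$ for an average and $[H]=\{1,\dots,H\}$. A contraction is an operator of norm at most one on a finite-dimensional Hilbert space. The box norm of Gowers~\cite{G} is defined, for $F:[H]^l\to{\mathbb C}$, by
$$\|F\|_\square^{2^l}=\E_{h^0,h^1\in[H]^l}\prod_{\omega\in\{0,1\}^l}{\mathcal C}^{|\omega|}F(h_1^{\omega_1},\dots,h_l^{\omega_l}),$$
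where ${\mathcal C}$ denotes complex conjugation. The usual Cauchy--Schwarz inequality for this norm extends to tensor products.

\begin{lemma}\label{box}
Let $T_1,\dots,T_l$ be contraction-valued functions on $[H]^l$, with $T_i$ independent of the $i$-th variable. Then
$$\bigl\|\E_h\,F(h)\,T_1(h)\otimes\dots\otimes T_l(h)\bigr\|\le\|F\|_\square.$$
\end{lemma}

\begin{proof}
If $l=1$, then $T_1$ is constant and $\|F\|_\square=|\E F|$. Let $l\ge2$, write $h=(a,h')$, and apply the operator to a unit vector $f$. Since $T_1$ is a contraction which does not depend on $a$, the square of the norm of the result is at most
\begin{multline*}
\E_{h'}\Bigl\|\E_aF(a,h')\Bigl(1\otimes\bigotimes_{i\ge2}T_i(a,h')\Bigr)f\Bigr\|^2\\
\le\E_{a,b}\Bigl\|\E_{h'}F(a,h')\overline{F(b,h')}\bigotimes_{i\ge2}T_i(b,h')^*T_i(a,h')\Bigr\|.
\end{multline*}
For fixed $a$ and $b$, the operators $T_i(b,h')^*T_i(a,h')$ are contractions which do not depend on the $i$-th variable. By induction, the right side is at most $\E_{a,b}\|F(a,\cdot)\overline{F(b,\cdot)}\|_\square$. By H\"older's inequality, this is at most $\|F\|_\square^2$.
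\end{proof}

We combine this with Weil's bound, in the manner of \cite{GR}.

\begin{lemma}\label{vdC}
Let $\xi$ be a primitive character to a squarefree modulus $m$, and let $m_1,\dots,m_l$ be positive integers prime to $m$. Let $T_i$ be a contraction-valued function on $\Z$ with period $m_i$. Suppose that $H^{2l+4}\le m$, and let
\begin{equation}\label{4.1}
z=z_0+m_1h_1+\dots+m_lh_l,
\end{equation}
with $z_0\in[m]$ and $h\in[H]^l$ independent and uniformly distributed. Then, for every $b\in\Z$,
$$\bigl\|\E\,\xi(b+z)\,T_1(z)\otimes\dots\otimes T_l(z)\bigr\|\ll_lH^{-2^{-l}}.$$
\end{lemma}

\begin{proof}
The operator $T_i(z)$ does not depend on $h_i$. Apply Lemma~\ref{box} for each $z_0$, and then H\"older's inequality. This bounds the $2^l$-th power of the norm by
\begin{equation}\label{4.2}
\E_{h^0,h^1}\Bigl|\E_{z_0}\prod_\omega{\mathcal C}^{|\omega|}\xi\Bigl(z_0+\sum_im_ih_i^{\omega_i}\Bigr)\Bigr|.
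\end{equation}
Let $\Delta=\prod_i(h_i^1-h_i^0)$. The terms with $\Delta=0$ contribute at most $l/H$. For the other terms we factor the inner average over the primes $p\mid m$.

Suppose that $p\nmid\Delta$, and let $a_i=m_i(h_i^1-h_i^0)$. After a translation, and apart from at most $2^l$ terms, the sum modulo $p$ is $\sum_z\prod_{c\in\F_p}\xi_p(z+c)^{e_c}$, where
$$\sum_ce_cX^c=\prod_{i=1}^l(1-X^{a_i})\quad\text{in }\Z[X]/(X^p-1).$$
Let $r$ be a prime dividing the order of $\xi_p$, so that $r\ne p$. The right side does not vanish at a primitive $p$-th root of unity in $\overline{\F}_r$. Hence some $e_c$ is not divisible by the order of $\xi_p$. Weil's bound \cite[Theorem 11.23]{IK} therefore shows that the sum is at most $2^{l+1}\sqrt p$ in absolute value.

It follows that, for $\Delta\ne0$, the inner average in \eqref{4.2} is
$$\ll_lm^{\frac14}\bigl((m,\Delta)/m\bigr)^{\frac12}\le m^{-\frac14}H^{\frac l2}\le H^{-1}.$$
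So \eqref{4.2} is $O_l(H^{-1})$, as required.
\end{proof}

\begin{proof}[End of Proof of Theorem~\ref{RS}]
We now prove \eqref{3.10}. Let $\mu=\mu_1\le\dots\le\mu_n$ be the successive minima of $\Z^nx$. Their product is comparable to one, so $1\ll\mu_n\ll\mu^{1-n}$. Recall that $\|U(v)\|\le1$ and $U(0)=0$. Counting lattice points gives
\begin{equation}\label{4.3}
\|\Sigma\|\ll\rho^n\mu^{-n}\quad(\rho>0),\qquad\|\Sigma\|\ll\rho^n\mu^{1-n}\quad(\rho\ge1).
\end{equation}
The first bound settles the range $\rho\le q^\gamma$. The second gains a factor of $\mu$, and will handle lattices with a short vector.

For the other lattices we shall shift the sum. Let $L\subset\Z^n$ be a sublattice such that $Lx$ contains $n$ independent vectors of length $O(\rho)$. Then a ball of radius $O(\rho)$ contains $O(\rho^n/[\Z^n:L])$ points of $Lx$. Let $w$ be a random element of $L$ with $|wx|\le Y\ll\rho$. Replacing $v$ by $v+w$, and using the fact that $\Phi_\infty$ is Lipschitz, we get
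\begin{equation}\label{4.4}
\Bigl\|\sum_{v\in L}\Phi_\infty(vx/\rho)U(v)\Bigr\|\ll\frac{\rho^n}{[\Z^n:L]}\Bigl(\frac Y\rho+\sup_{v\in L}\|\E\,U(v+w)\|\Bigr).
\end{equation}

Suppose first that $\rho\ge q^3$. By \eqref{4.3} we may assume that $\mu\ge\rho^{-1/(2n)}$, and hence that $\mu_n\ll\rho^{1/2}$. Take $L=\Z^n$, and let $w$ run over representatives for $\Z^n/qM\Z^n$ with $|wx|\ll q\mu_n\ll\rho^{5/6}$. By \eqref{1.3} there is a prime $p\mid q$ at which $\chi_p^n$ is ramified, and for this prime \eqref{3.6} gives $\sum_{v\in\F_p^n}U_p(v)=0$. So $\E\,U(v+w)=0$ by the Chinese remainder theorem, and \eqref{4.4} yields $\|\Sigma\|\ll\rho^{n-1/6}$.

We are left with the range $q^\gamma\le\rho\le q^3$, where it suffices to save a fixed power of $q$. Let $y=q^\theta$ and $\eta_1=\min(\eta,\theta/2)$. The conductor of $\chi^n$ has a divisor $q_0$ with
$$q^{\eta_1}\le q_0\le y.$$
Indeed, we can take the conductor itself if it is at most $y$. Otherwise we take a prime factor exceeding $\sqrt y$ or, if there is none, multiply prime factors until the product first exceeds $\sqrt y$.

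Next, merge the prime factors of $q/q_0$ for as long as the products stay at most $y$. At the end at most one factor is less than or equal to $\sqrt y$. Adding factors equal to $1$ if necessary, we can write
$$q/q_0=m_1\cdots m_{l-1},\qquad m_i\le y,\qquad l=\lfloor2/\theta\rfloor+2.$$
We also put $m_l=M$, which is at most $y$ since $q$ is large. Let $H=\lfloor q^{c_1}\rfloor$, where
$$c_1=\min\Bigl(\frac{\eta_1}{4n(2l+4)},\ \frac{\gamma-(2-\frac1n)\theta}2\Bigr).$$
By \eqref{4.3} we may assume that $\mu\ge q_0^{-1/(2n)}$.

For each choice of lines $\ell_p\subset\F_p^n$, $p\mid q_0$, consider the lattice
$$L=\{v\in\Z^n:\ v\bmod p\in\ell_p\text{ for all }p\mid q_0\}.$$
It has index $q_0^{n-1}$, and there are $O(q^\epsilon q_0^{n-1})$ such lattices. Every $v$ with $U(v)\ne0$ lies in exactly one of them. So $\Sigma$ is the sum of the corresponding sums over $v\in L$. We may apply \eqref{4.4} to each of these, because $L\supset q_0\Z^n$ and $q_0\mu_n\ll q_0^{3/2}\le\rho$.

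By Minkowski's theorem there is a nonzero $d\in L$ with $|dx|\ll q_0^{1-1/n}$. Let $e$ be the product of the primes $p\mid q_0$ which divide $d$, and put $m=q_0/e$. Since $e\mu\le|dx|$, we have
$$m\gg q_0^{1/(2n)}\ge q^{\eta_1/(2n)}.$$
In particular, $H^{2l+4}\le m$ for large $q$. We take $w=zd$, with $z$ as in \eqref{4.1}. Then
\begin{equation}\label{4.5}
|wx|\ll Hy\cdot y^{1-\frac1n}\le\rho/H.
\end{equation}

Fix $v\in L$. For $p\mid e$, the operator $U_p(v+zd)$ does not depend on $z$. For $p\mid m$, the vector $d$ spans $\ell_p$, and so $v\equiv bd\pmod m$ for some integer $b$. By \eqref{3.6},
$$\bigotimes_{p\mid m}U_p(v+zd)=\xi(b+z)\bigotimes_{p\mid m}U_p(d),$$
where $\xi$ is the Dirichlet character modulo $m$ given on units by $\prod_{p\mid m}\chi_p^{-n}$. It is primitive, because $m$ divides the conductor of $\chi^n$. Grouping the remaining factors in \eqref{3.9} according to the $m_i$, we obtain
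$$U(v+zd)=\xi(b+z)\,T_0\otimes T_1(z)\otimes\dots\otimes T_l(z).$$
Here $T_0$ is a contraction independent of $z$, and $T_i$ is contraction-valued with period $m_i$. Lemma~\ref{vdC} now gives
$$\|\E\,U(v+w)\|\ll H^{-2^{-l}}.$$

We insert this bound and \eqref{4.5} into \eqref{4.4}, and sum over the lattices $L$. The result is
$$\|\Sigma\|\ll q^\epsilon\rho^nH^{-2^{-l}},$$
which saves a fixed power of $q$. This proves Proposition~\ref{sum}, and with it Theorems~\ref{RS} and~\ref{main}.
\end{proof}

\newsection{Remarks on the hypotheses}

Theorem~\ref{main} does not cover all characters, and we close by saying where each restriction enters.

The bound on the prime factors of $q$ is needed for the shifts in \eqref{4.1}. To get $\beta<\frac{n^2-1}2$ we must find cancellation in \eqref{3.9} when $\rho$ is slightly smaller than $q^{(n-1)/(2n)}$, and every period $m_i$ has to fit inside this range. For prime $q$ the sum cannot be shifted by a period at all. Lemma~\ref{local}, Lemma~\ref{mass} and \eqref{3.8} do not use \eqref{1.3} beyond the fact that $q$ is squarefree. So \eqref{1.4} would follow for prime moduli if one could prove \eqref{3.10} for them with some $\gamma<\frac{n-1}{2n}$. We do not know how to do this.

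The condition on $\chi^n$ is needed because the only oscillation that we use is the scalar factor $\chi_p(\lambda)^{-n}$ in \eqref{3.6}. In particular, our argument gives nothing for cubic characters when $n=3$, or for quadratic and quartic characters when $n=4$. In these cases one would have to exploit the dependence of $U_p(v)$ on the line spanned by $v$.

Finally, the assumption $n\le4$ is used only to know that the quotient in \eqref{1.1} is entire. The exponent $\delta$ can be computed from the proof, but it is very small. This is due to the $l$ applications of the Cauchy--Schwarz inequality in \S4 and to the exponential decay of harmonic measure in a strip in \S2.

\end{document}
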